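\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\checkmark$}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\def\Z{\mathbb Z}\def\F{\mathbb F}\def\Gm{\mathbb G_m}
\def\Ql{\overline{\mathbb Q}_\ell}\def\Fl{\overline{\mathbb F}_\ell}
\def\cO{\mathcal O}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cF{\mathcal F}
\def\cX{\mathcal X}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\rb{\bar\rho}\def\p{\mathfrak p}\def\fa{\mathfrak a}\def\fn{\mathfrak n}
\def\kk{\boldsymbol k}
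\newcommand{\tw}[1]{\langle #1\rangle}

\title{On the cuspidal generators of the Hall algebra of a curve modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
\textit{A hidden harmony is stronger than a visible one.}\\ Heraclitus
\end{flushright}

\tableofcontents

\section*{Introduction}

Ramanujan's congruence $\tau(p)\equiv 1+p^{11}\pmod{691}$ shows that a cusp form and an Eisenstein series can have the same Hecke eigenvalues modulo a prime dividing a special value of an $L$-function. Ribet \cite{Ri} and Mazur \cite{Ma} made such congruences a basic tool, and Harder \cite{Ha} and Bergstr\"om--Dummigan \cite{BD} conjectured analogues in higher rank. For $GL(n)$ over a local field the corresponding question was settled by Vign\'eras \cite{Vi}, building on work of Dipper and James. Modulo $\ell$, the supercuspidal support of a cuspidal representation is either a single supercuspidal representation, or a full cycle of twists of one, repeated $\ell^e$ times. The aim of this paper is a global classification of the same kind, for $GL(n)$ over a function field and for every $n$.

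Kapranov \cite{Ka} assembled the unramified automorphic forms of all the groups $GL(n)$ on a projective curve $X$ into its Hall algebra $\mathbf H_X$. Together with the torsion sheaves, the cusp forms generate this algebra, and their Rankin--Selberg $L$-functions play the role of a Cartan matrix. For an elliptic curve, Burban and Schiffmann \cite{BS} computed the spherical part of $\mathbf H_X$ and an integral form of it, and Fratila \cite{Fr} described the other parts. Higher genus is treated in \cite{NSS}. In characteristic zero the Hecke operators separate each cuspidal generator from all products. Modulo $\ell$ they no longer do so: a system of Hecke eigenvalues then determines only a semisimple $\Fl$-local system, and that of a cusp form may be reducible. We determine which ones occur, allowing also arbitrary ramification at a fixed finite set of places.

Let $U$ be a smooth geometrically connected curve over $\F_q$ and let $\ell$ be an odd prime not dividing $q$. All Galois representations are continuous. A semisimple representation $\rb:\pi_1(U)\to GL_n(\Fl)$ will be called \emph{cuspidal} if it is the semisimplified reduction of an irreducible representation $\pi_1(U)\to GL_n(\Ql)$. By L.~Lafforgue's theorem \cite{La}, this means that $\rb$ gives the Hecke eigenvalues modulo $\ell$ of a cusp form on $GL(n)$ unramified on $U$. For two $\Fl$-representations put
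$$\nu(\sigma,\tau)=\ord_{T=1/q}L(U,\sigma\otimes\tau^\vee,T),\qquad L(U,\sigma\otimes\tau^\vee,T)\in\Fl(T).$$

\begin{main}
Let $\rb$ be semisimple and reducible. Assume that
\begin{itemize}
\item[(H)] $U$ is affine, or $\Hom_{\pi_1(U)}(\rb,\rb(1))=0$.
\end{itemize}
Then $\rb$ is cuspidal if and only if the following conditions hold:
\begin{itemize}
\item[(C1)] $\nu(\sigma,\rb)\ge0$ and $\nu(\rb,\sigma)\ge 0$ for every irreducible constituent $\sigma$ of $\rb$;
\item[(C2)] $\nu(\rb',\rb'')>0$ whenever $\rb=\rb'\oplus\rb''$, where $\rb',\rb''$ are non-zero and have no common constituent;
\item[(C3)] if $\nu(\rb,\rb)=0$, the greatest common divisor of the multiplicities of the constituents is $\ell^e$ for some $e\ge0$.
\end{itemize}
\end{main}

An irreducible $\rb$ is always cuspidal (see below), so the classification is complete for affine curves. There is no restriction on the rank, the image or the multiplicities of $\rb$, and $\ell$ may be smaller than $n$. The numbers $\nu(\sigma,\tau)$ define a quiver. If $\ell$ does not divide the ranks of the constituents, the theorem says that $\rb$ is cuspidal exactly when its multiplicities form the dimension vector of a \emph{simple} representation of this quiver, as classified by Le Bruyn and Procesi \cite{LP}, or $\ell^e$ times such a vector when the quiver is a cycle. The local classification recalled above has the shape of the cyclic case.

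For two constituents we obtain an analogue of Harder's conjecture for all maximal parabolic subgroups of $GL(n)$, together with its converse. We also obtain an analogue of Mazur's criterion in every rank, and we find the dimensions of the irreducible $\ell$-adic representations of the $\ell$-class field tower of $X$ when $\ell\nmid q-1$. Projective curves on which (H) fails are not covered. The statement is false for some of them (Section 7.4), and we do not know what should replace it.

Let us describe the earlier work. The lifting of irreducible $\rb$ rests on de Jong's conjecture \cite{dJ}, proved for odd $\ell$ by Gaitsgory \cite{Ga}; see also B\"ockle--Khare \cite{BK}, and Luo \cite{Lu} for the general statement. For reducible $\rb$, the lifts of \cite{Lu} are direct sums. Fakhruddin, Khare and Patrikis \cite{FKP} construct irreducible lifts of many reducible representations, including non-semisimple ones, but they need auxiliary ramified places, a large $\ell$, and hypotheses on the image which exclude the trivial representation. The criteria at a given level that we know of concern $GL(2)$: see \cite{Ma,Yo,BM,LW} over $\mathbb Q$ and \cite{Pa,PW} over $\F_q(t)$. The necessity of (C2) is Ribet's lemma in the form given by Bella\"\i che \cite{Be}, and quivers of extensions are a familiar tool in deformation theory \cite{BC,WE}. The main point of the theorem is the sufficiency.

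Following de Jong and Drinfeld \cite{Dr} (see also \cite{Li}), we view arithmetic local systems as fixed points of Frobenius on a space of geometric ones. We replace Frobenius by a polynomial self-map of a space of tuples of matrices, an object used in another context by Borisov and Sapir \cite{BoS}. Such a map can be deformed freely. We cut $\rb$ into a cyclic sequence of smaller pieces and lift each of them by induction. Closing up the cycle is then a \emph{single} equation on the space of deformations. At a generic point of the divisor so defined, the quiver is either a cycle, which we treat by hand, or has smaller multiplicities. This step was suggested by Reineke's use of covering quivers \cite{Re}. The finiteness theorem of de Jong and Gaitsgory carries the resulting fixed point back to the true Frobenius, and the theory of weights shows that it is irreducible.

Section 1 recalls the arithmetic results we use, and Section 2 contains the combinatorics. Sections 3 and 4 study fixed points of polynomial maps, and Section 5 proves the existence theorem for them. The Main Theorem is deduced in Section 6 and applied in Section 7. Section 8 is a summary. The polynomial model of Frobenius is constructed in the Appendix.

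\section{Local systems on a curve}

\para{1.1} Put $\overline U=U\otimes\overline\F_q$, $\Pi=\pi_1(U)$ and $\overline\Pi=\pi_1(\overline U)$. Let $\Pi_\infty$ be the kernel of $\Pi\to\widehat\Z\to\Z_\ell$. The group $\Pi_\infty/\overline\Pi$ has order prime to $\ell$. We fix a splitting $\Pi=\Pi_\infty\rtimes\Z_\ell$ and a topological generator $\gamma$ of the second factor.

\begin{lem}\label{L:coh}
Assume \textup{(H)}. Let $\sigma,\tau$ be constituents of $\rb$ and put $H=\Hom(\sigma,\tau)$. Then $H^2(\Pi_\infty,H)=0$, the space $H^1(\Pi_\infty,H)$ is finite-dimensional, and
$$\nu(\sigma,\tau)=\dim H^1(\Pi_\infty,H)-\dim H^0(\Pi_\infty,H).$$
\end{lem}

\begin{proof}
The space $H^i(\Pi_\infty,H)=H^i(\overline\Pi,H)^{\Pi_\infty/\overline\Pi}$ is the generalized eigenspace of Frobenius for the eigenvalue $1$. The map $H^i(\overline\Pi,H)\to H^i(\overline U,H)$ is bijective for $i\le1$ and injective for $i=2$. The space $H^2(\overline U,H)$ vanishes if $U$ is affine, and is dual to $\Hom_{\overline\Pi}(\tau,\sigma(1))$ otherwise. So by (H) it does not contain the eigenvalue $1$. By the trace formula modulo $\ell$ \cite{D1}, $\nu(\sigma,\tau)$ is the alternating sum, with signs $(-1)^{i+1}$, of the multiplicities of the eigenvalue $q$ in $H^i_c(\overline U,H^\vee)$. Poincar\'e duality gives the result.
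\end{proof}

\para{1.2} We use two deep theorems.

\begin{theo}[\cite{La,D2}]\label{T:weights}
One can attach a real number $w(\tau)$ to each irreducible $\Ql$-representation $\tau$ of $\Pi$, so that $H^1(\overline\Pi,\Hom(\tau,\tau'))^\Pi\ne0$ implies $w(\tau')\le w(\tau)-1$.
\end{theo}

Indeed, fix $\iota:\Ql\simeq\mathbb C$. By \cite[1.3.4]{D2} and \cite[Th\'eor\`eme VII.6]{La}, each $\tau$ is $\iota$-pure of some weight $w(\tau)$. By \cite[3.3.5, 3.3.10]{D2}, the weights of $H^1(\overline U,\Hom(\tau,\tau'))$ are at least $w(\tau')-w(\tau)+1$.

\begin{theo}[\cite{dJ,Ga}]\label{T:dJ}
Let $K$ be a local field of odd characteristic $\ell$. Let $U'$ be a smooth geometrically connected curve over a finite field of characteristic different from $\ell$. Then every representation $\pi_1(U')\to GL_r(K)$ has finite image on the geometric fundamental group.
\end{theo}

This is \cite[Conjecture 2.3]{dJ}. It is reduced in \cite[Theorem 2.17]{dJ} to the case treated in \cite{Ga}, whose main text deals with $\ell>2r$ and whose Appendix A deals with all odd $\ell$. We use it only for $r\le n$, and it is our only reason for assuming $\ell$ odd.

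\section{Quivers and necklaces}

\para{2.1} Let $\Sigma$ be a set, equipped with integers $\epsilon(\sigma)\ge1$ and $a(\sigma,\tau)\ge0$ such that both $\epsilon(\sigma)$ and $\epsilon(\tau)$ divide $a(\sigma,\tau)$. Define a bilinear form on the monoid $\mathbb N\Sigma$ by
\begin{equation}\label{E:form}
\nu(\sigma,\sigma)=a(\sigma,\sigma)-\epsilon(\sigma),\qquad \nu(\sigma,\tau)=a(\sigma,\tau)\quad(\sigma\ne\tau).
\end{equation}
The elements of $\Sigma$ are called irreducible. The quiver $Q(V)$ of a non-zero element $V=\sum d_\sigma\sigma$ has as vertices the constituents of $V$, that is, the $\sigma$ with $d_\sigma>0$, and it has $a(\sigma,\tau)$ arrows from $\sigma$ to $\tau$. Condition (C2) for $V$ says that $Q(V)$ is strongly connected. Condition (C1) says that
\begin{equation}\label{E:C1}
d_\sigma\le\sum_\tau\frac{a(\sigma,\tau)}{\epsilon(\sigma)}d_\tau,\qquad d_\sigma\le\sum_\tau\frac{a(\tau,\sigma)}{\epsilon(\sigma)}d_\tau,
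\end{equation}
where all the coefficients are integers. It implies that $\nu(\tau,V)\ge0$ and $\nu(V,\tau)\ge0$ for all $\tau\in\Sigma$, and that $Q(V)$ contains an oriented cycle. Loops count as cycles.

We say that $V$ is \emph{balanced} if it is irreducible or satisfies (C1) and (C2). A balanced $V$ is \emph{isotropic} if $\nu(V,V)=0$. It is \emph{admissible} if it is either multiplicity free or not isotropic.

\begin{lem}\label{L:iso}
Let $V$ be isotropic. Then $V=d\delta$ with $\delta=\sum_{i\in\Z/r}\sigma_i$, where the $\sigma_i$ are distinct, the only arrows go from $\sigma_i$ to $\sigma_{i+1}$, and all the numbers $a(\sigma_i,\sigma_{i+1})$ and $\epsilon(\sigma_i)$ are equal. In particular $\nu(\delta,\sigma_i)=\nu(\sigma_i,\delta)=0$. A balanced summand of $V$ is irreducible or a multiple of $\delta$.
\end{lem}

\begin{proof}
All the inequalities \eqref{E:C1} are equalities. So a constituent $\sigma$ of minimal multiplicity has a single successor $\tau$, with $d_\tau=d_\sigma$ and $a(\sigma,\tau)=\epsilon(\sigma)$. Repeating this and using (C2), we obtain the cycle. Since $\epsilon(\sigma_{i+1})$ divides $a(\sigma_i,\sigma_{i+1})=\epsilon(\sigma_i)$, these numbers are all equal. The last assertion follows from \eqref{E:C1}.
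\end{proof}

\para{2.2} A \emph{necklace} is a sequence $(V_a)_{a\in\Z/k}$ of balanced elements, with $k\ge2$, such that $\nu(V_a,V_{a+1})>0$ for all $a$, and such that the $V_a$ are distinct if $k>2$.

\begin{lem}\label{L:sum}
The sum $V$ of a necklace is admissible.
\end{lem}

\begin{proof}
There is an arrow from $Q(V_a)$ to $Q(V_{a+1})$, which gives (C2). We have $\nu(\sigma,V_a)\ge0$ unless $V_a=\sigma$. In that case $\nu(\sigma,V_a)\ge-\epsilon(\sigma)$, whereas $\nu(\sigma,V_{a+1})$ is a positive multiple of $\epsilon(\sigma)$. Hence $\nu(\sigma,V)\ge0$, and likewise $\nu(V,\sigma)\ge0$.

Suppose that $V$ is isotropic. A multiple of $\delta$ pairs to zero with every summand of $V$. So by Lemma \ref{L:iso} each $V_a$ is some $\sigma_i$, we have $r\ge2$, and $V_a=\sigma_i$ forces $V_{a+1}=\sigma_{i+1}$. If $k>r$, then $k>2$ and some term is repeated. Thus $k=r$ and $V=\delta$.
\end{proof}

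\begin{prop}\label{P:neck}
Every reducible admissible $V$ is the sum of a necklace whose terms are admissible.
\end{prop}

\begin{proof}
If $V$ is isotropic, take the $\sigma_i$. Otherwise write $V=V_1+\dots+V_k$ with admissible terms and with $k\ge2$ as small as possible. Fix $a$ and put $V'=V-V_a$. We claim that $\nu(V_a,V')>0$.

If $V_a$ fails (C1), it is irreducible with $\nu(V_a,V_a)<0$, and the claim follows from $\nu(V_a,V)\ge0$. Suppose that $V_a=\sum e_\sigma\sigma$ satisfies (C1) and that the claim fails. Then $\nu(V_a,\tau)=0$ for every constituent $\tau$ of $V'$. So no arrow of $Q(V)$ leaves $Q(V_a)$, and $Q(V_a)=Q(V)$ by (C2). Moreover $\nu(V',\tau)=\nu(V,\tau)\ge0$ for these $\tau$. Thus every vertex of $Q(V')$ has a predecessor in $Q(V')$, and $Q(V')$ contains an oriented cycle $(\tau_j)$. Along it,
$$e_{\tau_j}=\sum_\sigma\frac{a(\sigma,\tau_j)}{\epsilon(\tau_j)}e_\sigma\ge e_{\tau_{j-1}}.$$
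These must be equalities. So $\tau_{j-1}$ is the only predecessor of $\tau_j$ in $Q(V)$, and $a(\tau_{j-1},\tau_j)=\epsilon(\tau_j)$. By (C2) the cycle contains all the vertices of $Q(V)$, and by \eqref{E:C1} the multiplicities of $V$ are equal. Then $V$ is isotropic, a contradiction.

Draw an edge $a\to b$ whenever $a\ne b$ and $\nu(V_a,V_b)>0$. By the claim, this graph has an oriented cycle. Choose a shortest one, $(b_s)_{s\in\Z/j}$. Suppose that $j>2$ and $V_{b_s}=V_{b_t}$ with $s\ne t$. Exchanging $s$ and $t$ if needed, we have $t\ne s+1$, and the edge $b_t\to b_{s+1}$ gives a shorter cycle. So $(V_{b_s})$ is a necklace. Its sum is admissible by Lemma \ref{L:sum}, and the minimality of $k$ gives $j=k$.
\end{proof}

\section{Fixed points of polynomial maps}

\para{3.1} Let $A$ be the free associative algebra on $x_1,\dots,x_m$, over a commutative ring which will be clear from the context. We identify a tuple $g=(g_1,\dots,g_m)\in A^m$ with the endomorphism $x_i\mapsto g_i$ of $A$. A \emph{$g$-module} is a free module $V$ of finite rank, with endomorphisms $x_i$ and an automorphism $z$ such that
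\begin{equation}\label{E:fix}
z^{-1}g_i(x)z=x_i\qquad(1\le i\le m).
\end{equation}
Its \emph{twist} $V\tw t$ by a unit $t$ is obtained by replacing $z$ with $tz$. The word ``irreducible'' will refer to $g$-modules, and the word ``simple'' to $A$-modules.

For two $g$-modules put $H=\Hom(V,V')$. The complex
$$\partial:H\to\Der(A,H)=H^m,\qquad(\partial u)(b)=bu-ub,$$
computes $\Hom_A(V,V')$ and $\Ext^1_A(V,V')$. It has an endomorphism $\Phi$, given by $\Phi u=z^{-1}uz$ and $(\Phi\xi)(b)=z^{-1}\xi(g(b))z$. Put
$$L(V,V';T)=\frac{\det(1-T\Phi\,|\,H^m)}{\det(1-T\Phi\,|\,H)},$$
and, over a field, $\nu(V,V')=\ord_{T=1}L(V,V';T)$. We have
\begin{equation}\label{E:twist}
L(V\tw s,V'\tw t;T)=L(V,V';sT/t).
\end{equation}
Under the variation $x\mapsto x+\xi$, $z\mapsto z(1+\eta)$, the linearization of \eqref{E:fix} is
\begin{equation}\label{E:lin}
(\xi,\eta)\longmapsto(\Phi-1)\xi+\partial\eta .
\end{equation}
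Its cokernel is the cokernel of $\Phi-1$ on $\Ext^1_A$.

\begin{lem}\label{L:cliff}
Let $\sigma,\tau$ be irreducible $g$-modules over an algebraically closed field.
\begin{enumerate}
\item[i)] As an $A$-module, $\sigma$ is a direct sum of pairwise non-isomorphic simple modules, permuted cyclically by $z$. Let $f(\sigma)$ be their number.
\item[ii)] A scalar $t$ is an eigenvalue of $\Phi$ on $\Hom_A(\sigma,\tau)$ if and only if $\sigma\simeq\tau\tw t$. Moreover $\det(1-T\Phi\,|\End_A\sigma)=1-T^{f(\sigma)}$.
\item[iii)] $\det(1-T\Phi\,|\Ext^1_A(\sigma,\tau))$ is a polynomial in $T^{f(\sigma)}$, and also in $T^{f(\tau)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $z$ maps the image of $A$ in $\End\sigma$ into itself, hence onto itself. So the radical of this image kills $\sigma$, and $z$ permutes the isotypic components transitively. If there are $f$ of them, $z^f$ acts on a component $S\otimes M$ as $u\otimes v$, and an eigenline of $v$ generates a submodule. Thus $\dim M=1$. This proves i), and ii) follows. For iii), decompose $\Ext^1_A(\sigma,\tau)$ according to the simple summands of $\sigma$, or of $\tau$. The operator $\Phi$ shifts the pieces cyclically.
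\end{proof}

Let $\epsilon(\sigma)=\ord_{T=1}(1-T^{f(\sigma)})$, and let $a(\sigma,\tau)$ be the algebraic multiplicity of the eigenvalue $1$ of $\Phi$ on $\Ext^1_A(\sigma,\tau)$. By the lemma, $\nu$ is given by \eqref{E:form} and Section 2 applies to semisimple $g$-modules. In characteristic zero, $\epsilon(\sigma)=1$.

\para{3.2} Fix $n$ and an integer $N\ge(m+1)n^4$. We consider modules of rank at most $n$. Let $\cG=\mathbb A^D_\Z$ be the space of tuples $g$ of degree at most $N$, and let
$$\cX_n=\Spec\Z[M_n^m\times GL_n]^{GL_n}.$$
By \cite[Theorems 2 and 3]{Se}, this scheme is of finite type, modules of covariants are finite over its coordinate ring, closed invariant subsets have closed images in it, and its geometric points are the closed orbits. The closed orbits are the classes of semisimple tuples $(x,z)$. So there is a closed subset $\cM_n\subset\cG\times\cX_n$ whose geometric points are the pairs $(g,V)$, with $V$ a semisimple $g$-module of rank $n$. Let
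$$\cF_n\subset\cM_n$$
be the closure of the irreducible locus. We write $V\in\cF$ when $g$ and the rank are understood. The group $\Gm$ acts by twists. Its orbits are closed, since $\det z$ is a finite function from each orbit to $\Gm$.

A module over a discretely valued field whose invariants are integral has a stable lattice. Indeed, by the finiteness of covariants, all words in $x_i,z^{\pm1}$ are integral combinations of finitely many matrices. Hence, after extending fields, every specialization in $\cM_n$ is given by the semisimplified reduction of a lattice over a complete discrete valuation ring. In particular, direct summands specialize to direct summands.

Let $R$ be a complete noetherian local domain and $g\in\cG(R)$. Let $\overline R$ be the integral closure of $R$ in an algebraic closure of its fraction field. This is a henselian local ring, and the sign $\equiv$ will denote congruence modulo its maximal ideal. A \emph{family} over $R$ is a point $\widetilde V\in\cM_n(\overline R)$ above $g$. It has a fibre $\widetilde V_\p$ at each prime $\p$ of $\overline R$, in particular a generic and a special fibre. Families can be added and twisted. The constituents of the generic fibre are again families, because they have stable lattices at every discrete valuation which is non-negative on $R$. The coefficients of the numerator and the denominator of $L$ are invariant functions. So for two families $L=\prod(1-\alpha T)/\prod(1-\alpha'T)$ with $\alpha,\alpha'\in\overline R$, compatibly with passage to fibres.

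\para{3.3} We first prove Ribet's lemma in this setting.

\begin{lem}\label{L:ribet}
Every $V\in\cF$ satisfies \textup{(C2)}.
\end{lem}

\begin{proof}
Suppose that $V=V'\oplus V''$, with no common constituent and no arrow from $Q(V')$ to $Q(V'')$. Let $\sigma\subset V'$ and $\tau\subset V''$ be constituents. Then $\Phi-1$ is invertible on $\Hom_A(\sigma,\tau)$ and on $\Ext^1_A(\sigma,\tau)$. By \eqref{E:lin}, every extension of $\sigma$ by $\tau$ splits.

Write $V$ as the reduction of a lattice in an absolutely irreducible module, over a complete discrete valuation ring with uniformizer $\varpi$. Let $\Gamma$ be the order generated by $x_i,z^{\pm1}$, let $\mathfrak r$ be its radical, and let $1=e'+e''$ be idempotents lifting the projections onto $V'$ and $V''$. The splitting of extensions means that $M=e''\Gamma e'$ lies in $\mathfrak r^2+\varpi\Gamma$. Hence $M=e''\mathfrak re''M+Me'\mathfrak re'+\varpi M$. As $\mathfrak r$ is nilpotent modulo $\varpi$, we get $M=0$. This is impossible, since $\Gamma$ spans a full matrix algebra.
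\end{proof}

We call a semisimple $g$-module $V$ \emph{isolated} if, for each of its direct summands $V'\in\cF$, the fibre of $\cF\to\cG$ has dimension $1$ at $V'$. By the semicontinuity of fibre dimensions, a generization of an isolated module is isolated. The next lemma shows that the notion does not depend on $N$.

\begin{lem}\label{L:isol}
Let $V$ be a semisimple $g$-module over an algebraically closed field $\kappa$. Then $V$ is isolated if and only if the following holds. Whenever a family of $g$-modules over $\kappa[[t]]$ specializes to a direct summand of $V$ and has irreducible generic fibre, this fibre is a twist of a module defined over $\kappa$.
\end{lem}

\begin{proof}
If $V$ is isolated, the fibre of $\cF\to\cG$ coincides near $V'$ with the orbit of $V'$, which gives the condition. Conversely, assume the condition and take an integral curve through $V'$ in this fibre. One of its branches at $V'$ gives a family with generic fibre $\bigoplus\sigma_i\tw{t_i}$, where the $\sigma_i$ are defined over $\kappa$. If there is an arrow from $\sigma_i\tw{t_i}$ to $\sigma_j\tw{t_j}$, then $t_j/t_i$ is an eigenvalue of $\Phi$ on $\Ext^1_A(\sigma_i,\sigma_j)$, so it lies in $\kappa$. By Lemma \ref{L:ribet} all the ratios $t_j/t_i$ lie in $\kappa$. So the curve is an orbit, necessarily that of $V'$.
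\end{proof}

\begin{prop}\label{P:down}
Let $(g,V)\in\cF_n$ be isolated.
\begin{enumerate}
\item[i)] For every $R$ as above and every $\tilde g\in\cG(R)$ reducing to $g$, the module $V$ is the special fibre of a family in $\cF_n(\overline R)$ above $\tilde g$.
\item[ii)] $V$ is balanced.
\end{enumerate}
\end{prop}

\begin{proof}
i) The $mn^2$ equations \eqref{E:fix} define a subscheme of $\cG\times M_n^m\times GL_n$. At an isolated irreducible point its fibre over $\cG$ has dimension $n^2$. So it is a relative complete intersection there, and is flat over $\cG$. Let $Z$ be an irreducible component of $\cF_n$ through $(g,V)$. Its generic point is an isolated irreducible module, so $Z$ dominates $\cG$. As $Z$ is stable under twists, the map $(g,\det z):Z\to\cG\times\Gm$ is dominant. It is quasi-finite at $(g,V)$ and its target is normal. By Chevalley's criterion \cite[14.4.4]{EGA}, it is universally open near $(g,V)$.

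Pull this map back to $\Spec\overline R$, using $\tilde g$ and any lift of $\det z$. The local ring of the pullback at $V$ is finite over the henselian ring $\overline R$, and has a prime above $(0)$. The quotient by this prime is a domain finite over $\overline R$, so it equals $\overline R$.

ii) Assume that $V$ is reducible and let $\sigma$ be a constituent. Choose a family $\widetilde V$ over a discrete valuation ring, with special fibre $V$ and irreducible generic fibre. By i), $\sigma$ lifts to a family $\tilde\sigma$ over the same base. The two generic fibres are irreducible of different ranks, so by Lemma \ref{L:cliff} there is no non-zero $A$-linear map between them. Hence $L(\tilde\sigma,\widetilde V;T)$ and $L(\widetilde V,\tilde\sigma;T)$ are polynomials, and so are their reductions. This gives (C1), and Lemma \ref{L:ribet} gives (C2).
\end{proof}

\section{General position}

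In this section $\kappa$ is algebraically closed and $V$ is a semisimple $g$-module over $\kappa$. We call $V$ \emph{separated} if its distinct constituents are simple and pairwise non-isomorphic as $A$-modules.

\para{4.1} Let $\kappa_0$ be the prime field of $\kappa$, and put $c(g)=D-\operatorname{trdeg}_{\kappa_0}\kappa_0(g)$.

\begin{lem}\label{L:gen}
\textup{i)} If $Q(V)$ contains an oriented cycle, then $c(g)\ge1$.

\textup{ii)} If $V$ is separated and $Q(V)$ has $r$ vertices and $h$ arrows, then $c(g)\ge h-r+1$.
\end{lem}

\begin{proof}
Let $\sigma_1,\dots,\sigma_r$ be constituents of $V$, one in each twist class, and put $W=\bigoplus\sigma_i$. By Lemma \ref{L:cliff}, in a suitable basis the image of $A$ in $\End W$ is the algebra $B$ of all block diagonal matrices of some shape, and $z$ permutes the blocks. The algebra $B$ and the coset $\Omega=zB^\times$ are defined over $\kappa_0$. Put $b=\dim B\le n^2$.

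We now let $(g,x,z)$ vary in the variety $Z\subset\cG\times B^m\times\Omega$ of solutions of \eqref{E:fix} for which $x$ generates $B$. Fix $(x,z)$ and let $I$ be the kernel of $A\to B$. By Wedderburn's theorem, $A/I^2=B\oplus M$ with $M=I/I^2$. The bimodule $M$ has $m$ generators, so $\dim A/I^2\le b+mb^2\le N$. Hence every class modulo $I^2$ contains a polynomial of degree at most $N$. In particular the fibre of $Z$ over $(x,z)$ is an affine space of dimension $D-mb$, and $\dim Z=D+b$.

Restricting derivations to $I$ identifies $\Ext^1_A(W,W)$ with the space of bimodule maps $M\to\End W$. Let $\theta$ be conjugation by $z$, and let $\psi$ be any $\theta$-semilinear bimodule endomorphism of $M$. The endomorphism $(\theta,\psi)$ of $A/I^2$ is induced by some $g$ in the fibre, and for this $g$ we have $\Phi\xi=z^{-1}(\xi\circ\psi)z$. Write $\Phi_{ij}$ for the action of $\Phi$ on $\Ext^1_A(\sigma_i,\sigma_j)$. The map $g\mapsto(\Phi_{ij})$ is affine on the fibre, and we have just seen that its image contains $0$. In the separated case $\theta$ is inner, and the map is onto $\prod_{i,j}\End\Ext^1_A(\sigma_i,\sigma_j)$.

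In case i), let $Z'\subset Z$ be the locus where, for some cyclic sequence $(i_s)$ of length at most $n$, a product of one eigenvalue of each $\Phi_{i_si_{s+1}}$ equals $1$. It meets each fibre in a proper closed subset, so it has codimension at least $e=1$. In case ii), let $a_{ij}$ be the numbers of arrows of $Q(V)$. Let $Z'$ be the locus where, for some $(t_i)\in\Gm^r/\Gm$, each $t_j/t_i$ is an eigenvalue of $\Phi_{ij}$ of multiplicity at least $a_{ij}$. It has codimension at least $e=h-(r-1)$.

In both cases $Z'$ is a constructible set defined over $\kappa_0$, and by \eqref{E:twist} it contains the original point. It is stable under $(x,z)\mapsto(uxu^{-1},uvzu^{-1})$, where $u\in B^\times$ and $v$ is a central unit of $B$, because this only twists the $\sigma_i$ up to isomorphism. So the non-empty fibres of $Z'\to\cG$ have dimension at least $b$, and the image of $Z'$ has dimension at most $D-e$.
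\end{proof}

Let $R_g$ be the ring of power series in $D$ variables over $\kappa$ if $\kappa$ has characteristic zero, and over the Witt vectors of $\kappa$ otherwise. Adding the variables to the coefficients of (a lift of) $g$, we get the \emph{universal deformation} $\tilde g\in\cG(R_g)$. The map $\Spec R_g\to\cG$ is flat, so it does not increase codimensions of points. Lemma \ref{L:gen} i) therefore gives the following.

\begin{cor}\label{C:gen}
Let $\widetilde V$ be a family over $R_g$. If its generic fibre is balanced, then this fibre is irreducible. If $\p\cap R_g$ has height at most one and $Q(\widetilde V_\p)$ contains an oriented cycle, then the residue field at $\p$ has characteristic zero and $c(\tilde g_\p)=1$.
\end{cor}

\para{4.2} Every irreducible module that we construct comes in the end from the following lemma.

\begin{lem}\label{L:cycle}
Let $V=\bigoplus_{a\in\Z/r}\sigma_a$ be separated and multiplicity free, with $r\ge2$. Suppose that $Q(V)$ is the oriented cycle with arrows $\sigma_a\to\sigma_{a+1}$. Then $V\in\cF$.
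\end{lem}

\begin{proof}
Consider the subalgebra
$$\Gamma=\prod_{j\ge0}\Gamma_j\subset(\End V)[[s]],\qquad\Gamma_j=\bigoplus_a\Hom(\sigma_a,\sigma_{a+j})\,s^j .$$
It is finite and free over $\kappa[[w]]$, where $w=s^r$, and $\Gamma/w\Gamma=\Gamma_0\oplus\dots\oplus\Gamma_{r-1}$. The module $V$ is a solution of \eqref{E:fix} in $\Gamma_0$. For each $a$ choose a non-zero $\Phi$-invariant class in $\Ext^1_A(\sigma_a,\sigma_{a+1})$. By \eqref{E:lin}, these classes extend the solution to degree $1$. In degrees $2\le j\le r-1$ the map \eqref{E:lin} is onto, since there is no arrow from $\sigma_a$ to $\sigma_{a+j}$. We thus get a solution in $\Gamma/w\Gamma$, which we lift arbitrarily to $(x,z)\in\Gamma^m\times\Gamma^\times$.

The image of $A$ in $\Gamma_0\oplus\Gamma_1$ maps onto $\Gamma_0$, because $V$ is separated. The bimodule $\Gamma_1$ is a sum of $r$ pairwise non-isomorphic simple bimodules. The image contains each of them, since otherwise the corresponding extension of $A$-modules would split. As $\Gamma_0$ and $\Gamma_1$ generate $\Gamma/w\Gamma$, the map $A\to\Gamma/w\Gamma$ is onto. Its target has dimension at most $n^2\le N$. So by Nakayama's lemma the words in $x$ of length at most $N$ span $\Gamma$ over $\kappa[[w]]$.

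We may therefore write $zx_iz^{-1}-g_i(x)=w\,h_i(x)$ with $h\in\cG(\kappa[[w]])$. Then $V[[s]]$ is a $(g+wh)$-module which reduces to $V$. It is absolutely irreducible over $\kappa((s))$, because $\Gamma$ spans $(\End V)((s))$.
\end{proof}

\para{4.3} When two constituents are twists of each other, the arrows attached to them cannot be moved independently. We remove this difficulty by adding a variable.

\begin{prop}\label{P:sep}
Suppose that $\kappa$ has characteristic zero and that $V$ is isolated. There are a tuple $g^+$ in $m+1$ variables and a separated isolated $g^+$-module $V^+$, with the same rank, quiver and multiplicities as $V$, such that $V^+\in\cF$ implies $V\in\cF$.
\end{prop}

Here the degree bound for $m+1$ variables is any sufficiently large integer.

\begin{proof}
Let $S\subset\kappa^\times$ be the set of eigenvalues of $z$ on $V$. Choose $\Theta\in\kappa[y]$ with $\Theta(s)=s$ and $\Theta'(s)=0$ for all $s\in S$. Put $g^+=(g,\Theta(y))$. Let $V^+$ be $V$, with $y$ acting as the semisimple part of $z$. The constituents $\sigma^+$ of $V^+$ correspond to those of $V$. Since $zy^{-1}$ is unipotent on each of them, $\sigma^+\simeq\tau^+\tw t$ forces $t=1$. By Lemma \ref{L:cliff} ii), and since the characteristic is zero, $V^+$ is separated.

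Let $\cO$ be a complete discrete valuation ring containing $\kappa$, and let $g'\in\cG(\cO)$ reduce to $g$. Consider a $(g',\Theta)$-module over $\cO$ whose residual constituents are among those of $V^+$. The eigenvalues of $y$ are congruent to elements of $S$ and are permuted by $\Theta$. Now $\Theta$ at least doubles the valuation of their distance to $S$, so they lie in $S$. On a generalized eigenspace where $y=s+u$ we have $\Theta(y)-s\in u^2\kappa[u]$. Since $\Theta(y)$ is conjugate to $y$, this forces $u=0$. So $y=\Theta(y)$ is semisimple and commutes with $z$. As $z-y$ is residually nilpotent, we obtain:
\begin{itemize}
\item[$(*)$] $y$ acts by $s$ on the sum of the generalized eigenspaces of $z$ whose eigenvalues are congruent to $s$.
\end{itemize}
Therefore forgetting $y$ changes neither the submodules nor the homomorphisms of such modules, over the fraction field or over the residue field.

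It does not change $\nu$ either. Indeed, the new variable adds a $\Phi$-stable summand $H$ to $H^m$. On maps from the $s$-eigenspace of $y$ to the $s'$-eigenspace, $\Phi$ acts on this summand by $u\mapsto\mu\,z^{-1}uz$. Here $\mu=\Theta'(s)=0$ if $s=s'$, and $\mu=(\Theta(s)-\Theta(s'))/(s-s')=1$ otherwise. So each new eigenvalue is either $0$ or congruent to some $s/s'\ne1$.

In particular $V$ and $V^+$ have the same quiver. By $(*)$, if such a module is a twist of a constant module once $y$ is forgotten, then it is itself a twist of a constant module. So $V^+$ is isolated, by Lemma \ref{L:isol}.

Finally, suppose that $V^+\in\cF$. By Proposition \ref{P:down}, it lifts to a family of $(\tilde g,\Theta)$-modules over $R_g$ with balanced generic fibre. Forgetting $y$, we get a family which lifts $V$ and has balanced generic fibre. This fibre is irreducible by Corollary \ref{C:gen}.
\end{proof}

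\section{Existence of irreducible deformations}

\begin{theo}\label{T:alg}
Let $V$ be an isolated semisimple $g$-module of rank $n$ over an algebraically closed field $\kappa$. Suppose that one of the following holds:
\begin{enumerate}
\item[a)] $V$ is admissible;
\item[b)] $\kappa$ has characteristic $\ell>0$, and $V=\ell^e\delta$ with $e\ge1$ and $\delta$ isotropic and multiplicity free.
\end{enumerate}
Then $V\in\cF$.
\end{theo}

We argue by induction on $n$, for all $m$, $N$ and $\kappa$ at once. We may assume that $V$ is reducible. Let $V'$ be a proper admissible summand of $V$. By induction $V'\in\cF$, so by Proposition \ref{P:down} it lifts to a family in $\cF$ over $R_g$. All the fibres of this family are isolated, hence balanced, and its generic fibre is irreducible by Corollary \ref{C:gen}. We call such a family a \emph{good lift} of $V'$.

\para{5.1} The first step takes us from $g$ to a point of codimension one in $\cG$.

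\begin{lem}\label{L:glue}
The point $(g,V)$ is a specialization of a point $(g',W)$ of characteristic zero, where $c(g')=1$ and $W$ is reducible and admissible.
\end{lem}

\begin{proof}
By Lemma \ref{L:sum} and Corollary \ref{C:gen}, it suffices to find a family $\widetilde V$ over $R=R_g$ lifting $V$, and a prime $\p$ such that $\p\cap R$ has height at most one and $\widetilde V_\p$ is the sum of a necklace. Every non-unit of $\overline R$ lies in a prime satisfying the height condition. This follows from Krull's principal ideal theorem in a finite extension of $R$, and from going down.

\smallskip
\emph{Case} a). By Proposition \ref{P:neck}, $V$ is the sum of a necklace $(V_a)_{a\in\Z/k}$ with admissible terms. Choose good lifts $\widetilde V_a$, taking the same lift twice if $k=2$ and $V_1\simeq V_2$. Put $L_a(T)=L(\widetilde V_a,\widetilde V_{a+1};T)$. We claim that there are $\alpha_a\in\overline R$ with $\alpha_a\equiv1$, such that modulo any prime containing $\alpha_1\cdots\alpha_k-1$, each $L_a$ vanishes at $T=\alpha_a^{-1}$.

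Suppose first that the $V_a$ are pairwise non-isomorphic, and write $L_a$ in lowest terms. A factor $1-\alpha'T$ of the denominator gives $\widetilde V_a\simeq\widetilde V_{a+1}\tw{\alpha'}$ by Lemma \ref{L:cliff}, so $\alpha'\not\equiv1$. As $\nu(V_a,V_{a+1})>0$, the numerator has a factor $1-\alpha_aT$ with $\alpha_a\equiv1$, and this factor cannot cancel in any fibre.

Otherwise $k=2$, and Lemma \ref{L:cliff} gives
\begin{equation}\label{E:self}
L_1=L_2=\frac{\prod_j(1-\beta_jT^f)}{1-T^f},\qquad\beta_j\in\overline R .
\end{equation}
Since $\nu(V_1,V_1)>0$, two of the $\beta_j$, say $\beta_1$ and $\beta_2$, are congruent to $1$. Choose $\alpha_a\equiv1$ with $\alpha_a^f=\beta_a$. Modulo a prime containing $\alpha_1\alpha_2-1$ we have $\beta_1\beta_2=1$, so either both $\beta_1$ and $\beta_2$ equal $1$ or neither does. In each case \eqref{E:self} vanishes at $\alpha_1^{-1}$ and at $\alpha_2^{-1}$. This proves the claim.

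Take $\p$ containing $\alpha_1\cdots\alpha_k-1$, and put
$$\widetilde V=\bigoplus_{a=1}^k\widetilde V_a\tw{\alpha_1\cdots\alpha_{a-1}}.$$
Let $W_a$ be the fibre at $\p$ of the $a$-th summand. It is balanced. By \eqref{E:twist} and the claim, $\nu(W_a,W_{a+1})>0$ for all $a\in\Z/k$. If $k>2$, the $W_a$ are distinct because their specializations are. So they form a necklace.

\smallskip
\emph{Case} b). Choose a good lift $\tilde\delta$ of $\delta$, and write $L(T)=L(\tilde\delta,\tilde\delta;T)$ as in \eqref{E:self}. Since $\nu(\delta,\delta)=0$, exactly one of the $\beta_j$, say $\beta$, is congruent to $1$. Put $k=\ell^e$. Choose a root of unity $\zeta\in\overline R$ of $\ell$-power order such that $\zeta^f$ has order $k$. Then $\zeta\equiv1$ and $\tilde\delta\tw{\zeta^k}\simeq\tilde\delta$. Take $\p$ containing $\beta-\zeta^f$, and put
$$\widetilde V=\bigoplus_{a\in\Z/k}\tilde\delta\tw{\zeta^a},\qquad W_a=\tilde\delta_\p\tw{\zeta^a}.$$
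If $\ell$ were in $\p$, then $\beta$ would equal $1$ at $\p$. So $\tilde\delta_\p$ would be isotropic and its quiver would contain a cycle, contrary to Corollary \ref{C:gen}. Thus $\ell\notin\p$, and $\zeta^f$ has order $k$ modulo $\p$. The order of $L$ modulo $\p$ at $T=\zeta^{-j}$ is therefore $1$ if $j=1$ in $\Z/k$, it is $-1$ if $j=0$, and it is $0$ otherwise. This order equals $\nu(W_a,W_{a+j})$. So the $W_a$ are distinct and form a necklace.
\end{proof}

\para{5.2} We now prove Theorem \ref{T:alg}. The module $W$ of Lemma \ref{L:glue} is isolated, being a generization of $V$, and $W\in\cF$ implies $V\in\cF$. So it is enough to treat case a) in characteristic zero. We do this by a second induction, on the sum $s(V)$ of the squares of the multiplicities.

By Proposition \ref{P:sep} we may assume that $V=\sum d_i\sigma_i$ is separated. Apply Lemma \ref{L:glue} to $V$ and write $W=\sum e_j\tau_j$. If $\tau_j$ specializes to $\sum_ic_{ij}\sigma_i$, then
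$$s(V)=\sum_i\Bigl(\sum_jc_{ij}e_j\Bigr)^2\ge\sum_je_j^2=s(W).$$
If the inequality is strict, then $W\in\cF$ by induction.

Otherwise $(c_{ij})$ is a permutation matrix. The algebra $A$ maps onto $\prod\End\sigma_i$, hence onto $\prod\End\tau_j$ by Nakayama's lemma. So $W$ is separated. Since $c(g')=1$, Lemma \ref{L:gen} ii) shows that $Q(W)$ has no more arrows than vertices. It is strongly connected and has at least one arrow, so it is an oriented cycle. By \eqref{E:C1} the multiplicities of $W$ are equal, so $W$ is isotropic. Being admissible, it is multiplicity free. Being reducible, it has at least two constituents. Lemma \ref{L:cycle} now gives $W\in\cF$. \qed

\section{Proof of the Main Theorem}

\para{6.1} Let $\rb$ be semisimple of rank $n$ and satisfy (H). Let $\cO$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with uniformizer $\varpi$ and residue field $\kk$. We take $\kk$ so large that all the constituents of $\rb$ and of $\rb|_{\Pi_\infty}$ are defined over it. Let $\Lambda$ be the inverse limit of the finite quotients of $\cO[[\Pi_\infty]]$ whose simple modules all occur in $\rb|_{\Pi_\infty}$. The group $\Pi_\infty$ acts through $\Lambda$ on every lattice whose residual constituents occur in $\rb$.

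\begin{prop}\label{P:model}
There are topological generators $\lambda_1,\dots,\lambda_m$ of the $\cO$-algebra $\Lambda$ and a tuple $g$ of polynomials over $\cO$ with the following properties. Attach to a representation $V$ of $\Pi$ the operators $x_i=V(\lambda_i)$ and $z=V(\gamma)$.
\begin{enumerate}
\item[i)] This makes $\rb$ an isolated semisimple $g$-module, with the same constituents.
\item[ii)] For every direct summand $V'$ of $\rb$, it gives a bijection between the semisimple $\Ql$-representations of $\Pi$ with reduction $V'$ and the families of $g$-modules over $\cO$ with special fibre $V'$. The bijection preserves constituents.
\item[iii)] For two representations $V_1,V_2$ as in \textup{i)}, or two as in \textup{ii)}, and for $j=0,1$,
$$\det\bigl(1-T\Phi\,|\Ext^j_A(V_1,V_2)\bigr)=\det\bigl(1-T\gamma^{-1}\,|\,H^j(\Pi_\infty,\Hom(V_1,V_2))\bigr).$$
\end{enumerate}
\end{prop}

The proof is given in the Appendix. In characteristic $\ell$ the element $\gamma$ acts unipotently. So for constituents of $\rb$ we have
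\begin{equation}\label{E:dict}
\epsilon(\sigma)=\dim\End_{\Pi_\infty}\sigma,\qquad a(\sigma,\tau)=\dim\Ext^1_{\Pi_\infty}(\sigma,\tau).
\end{equation}
By Lemma \ref{L:coh}, the form $\nu$ of Section 3 agrees with that of the Introduction.

\para{6.2} Suppose that $\rb$ satisfies (C1)--(C3). By Lemma \ref{L:iso} it falls under case a) or b) of Theorem \ref{T:alg}, so $\rb\in\cF$. By Proposition \ref{P:down} it lifts to a family over $\cO$ whose generic fibre is balanced. By Proposition \ref{P:model}, this fibre comes from a semisimple representation $\rho$ of $\Pi$ with reduction $\rb$.

An arrow $\tau\to\tau'$ in $Q(\rho)$ gives a non-zero $\gamma$-invariant class in $H^1(\Pi_\infty,\Hom(\tau,\tau'))$. Restriction to $\overline\Pi$ is injective on this space, so $w(\tau')\le w(\tau)-1$ by Theorem \ref{T:weights}. Hence $Q(\rho)$ has no oriented cycle. As $\rho$ is balanced, it is irreducible.

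\para{6.3} Conversely, suppose that the reducible representation $\rb$ is the reduction of an irreducible $\rho$. Then $\rb\in\cF$ by Proposition \ref{P:model} ii), and Proposition \ref{P:down} gives (C1) and (C2).

Assume that $\nu(\rb,\rb)=0$, and write $\rb=d\delta$ as in Lemma \ref{L:iso}. By Lemma \ref{L:cliff} and \eqref{E:dict}, each $\sigma_i$ is a sum of $\epsilon(\sigma_i)$ distinct simple $\Lambda$-modules, permuted transitively by $\gamma$. Moreover $\dim\Ext^1_{\Pi_\infty}(\sigma_i,\delta)=\epsilon(\sigma_i)$. So exactly one arrow leaves each vertex of the quiver of extensions of $\Lambda/\varpi\Lambda$. Up to Morita equivalence, $\Lambda$ is a quotient of the completed path algebra of this quiver over $\cO$.

The closed paths at a vertex are powers of a single one, so $e\Lambda e$ is commutative for every primitive idempotent $e$. Let $\tau$ be an irreducible summand of $\rho|_{\Pi_\infty}$. Then $\dim e\tau\le1$, which means that the reduction of $\tau$ is multiplicity free. If two vertices lie in its support, there are paths between them in both directions which act non-trivially on $\tau$. So the support is a single vertex or a whole cycle, and its translates under $\gamma$ are equal or disjoint.

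By Lemma \ref{L:cliff}, $\rho|_{\Pi_\infty}$ is the sum of the distinct translates of $\tau$. Their number $f$ is a power of $\ell$, because $\Pi/\Pi_\infty=\Z_\ell$. The multiplicity $d$ equals $f$ divided by the number of translates of the support. So it is a power of $\ell$, which is (C3). \qed

\section{Applications}

\para{7.1} If $\rb$ is multiplicity free, then (C3) is automatic. So is (C1) once (C2) holds, since $\nu(\sigma,\rb-\sigma)$ and $\nu(\rb-\sigma,\sigma)$ are then positive multiples of $\epsilon(\sigma)$.

\begin{cor}\label{C:mf}
Let $\rb=\sigma_1\oplus\dots\oplus\sigma_r$ be multiplicity free, with $r\ge2$, and assume \textup{(H)}. For $i\ne j$ draw an arrow $i\to j$ when $L(U,\sigma_i\otimes\sigma_j^\vee,q^{-1})=0$. Then $\rb$ is cuspidal if and only if this graph is strongly connected.
\end{cor}

For $r=2$ this is the analogue of Harder's conjecture. Let $\pi_1,\pi_2$ be cusp forms whose $\ell$-adic Galois representations have irreducible and distinct reductions, and assume (H) for the sum. Then the Eisenstein series $\pi_1\boxplus\pi_2$ has the same Hecke eigenvalues modulo $\ell$ as some cusp form unramified on $U$ if and only if both values $L_U(\pi_1\times\pi_2^\vee,1)$ and $L_U(\pi_2\times\pi_1^\vee,1)$ vanish in $\Fl$.

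\begin{cor}
Let $\rb$ be any reducible semisimple representation of $\pi_1(U)$, not necessarily satisfying \textup{(H)}. There are infinitely many closed points $v$ such that $\rb$ is cuspidal on $U\setminus\{v\}$.
\end{cor}

\begin{proof}
By Chebotarev's theorem, choose $v$ whose Frobenius acts trivially on $\rb$ and whose degree is divisible by $\ell(\ell-1)$. Let $\sigma,\tau$ be constituents and let $r$ be the rank of $\sigma\otimes\tau^\vee$. Removing $v$ multiplies the $L$-function by $(1-T^{\deg v})^r$, which vanishes to order at least $3r$ at $q^{-1}$. The original $L$-function has at most $2r$ poles. So all the numbers $\nu(\sigma,\tau)$ become positive.
\end{proof}

\para{7.2} At the other extreme, let $\sigma$ be irreducible and satisfy (H), and let $d\ge2$. Then $\sigma^{\oplus d}$ is cuspidal if and only if $\nu(\sigma,\sigma)>0$, or $\nu(\sigma,\sigma)=0$ and $d$ is a power of $\ell$. For the trivial character this reads as follows.

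\begin{cor}
Suppose that $U$ is affine or that $\ell\nmid q-1$. Let $\lambda$ be the algebraic multiplicity of the eigenvalue $1$ of Frobenius on $H^1(\overline U,\F_\ell)$. The dimensions of the irreducible $\Ql$-representations of the maximal pro-$\ell$ quotient of $\pi_1(U)$ are: only $1$ if $\lambda=0$, all the powers of $\ell$ if $\lambda=1$, and all the positive integers if $\lambda\ge2$.
\end{cor}

\para{7.3} For $t\in\Fl^\times$, let $\chi_t$ be the character which sends the geometric Frobenius at $v$ to $t^{\deg v}$. If $\zeta_U$ denotes the zeta function modulo $\ell$, then
\begin{equation}\label{E:zeta}
\nu(\chi_s,\chi_t)=\ord_{T=s/qt}\zeta_U(T).
\end{equation}
Up to a twist, $\chi_1\oplus\chi_q\oplus\dots\oplus\chi_{q^{n-1}}$ gives the Hecke eigenvalues of the constant function on $GL(n)$.

\begin{cor}
Let $v\ne\infty$ be a closed point of $\mathbb P^1$ with residue field of order $q_v$, and let $U=\mathbb P^1\setminus\{v,\infty\}$. Suppose that $n\ge2$ and that $q$ has order at least $n$ modulo $\ell$. Then $\bigoplus_{i=0}^{n-1}\chi_{q^i}$ is cuspidal if and only if $\ell$ divides $(q_v^2-1)(q_v^3-1)\cdots(q_v^n-1)$.
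\end{cor}

\begin{proof}
Here $\zeta_U=(1-T^{\deg v})/(1-qT)$. So for $i\ne j$ there is an arrow $i\to j$ exactly when $q_v^{j-i+1}=1$ in $\F_\ell$. The arrows $i\to i-1$ are always present. If there is an increasing arrow, then all the increasing arrows of the same length are present, and the graph is strongly connected. If there is none, it is not. Now apply Corollary \ref{C:mf}.
\end{proof}

For $n=2$, the factors $q_v-1$ and $q_v+1$ correspond to the congruences found over $\mathbb Q$ by Mazur \cite{Ma} and by Lang--Wake \cite{LW}.

\para{7.4} Let $X$ be projective, and let $\omega_i$ be the eigenvalues of Frobenius on $H^1(\overline X,\Fl)$. The systems of Hecke eigenvalues of the spherical Hall algebra are the sums $\rb=\bigoplus\chi_t^{\oplus d_t}$. Hypothesis (H) says that $d_td_{qt}=0$ for all $t$. By \eqref{E:zeta}, the quiver then has one arrow $\omega_it\to t$ for each $i$ and $t$ such that both ends occur in $\rb$. So the zeta function alone decides which of these systems are congruent to a cuspidal generator.

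Let $X$ be elliptic, so that $\omega_1\omega_2=q$. Under (H), two consecutive arrows must carry the same label $i$. Hence a reducible $\rb$ as above is cuspidal if and only if $d_t$ is $\ell^e$ times the characteristic function of a coset of the group generated by $\omega_1$, or of that generated by $\omega_2$. This agrees with the description of cusp forms by induction from constant field extensions \cite{Fr}.

The same curves show that (H) cannot be omitted. Suppose that $\ell$ divides $\#X(\F_q)$ and that $q$ has order $r>1$ modulo $\ell$. Then $\{\omega_1,\omega_2\}=\{1,q\}$ and $\zeta_X=1$, so $\rb=\bigoplus_{t^r=1}\chi_t$ fails (C2). An eigenvector in $H^1(\overline X,\F_\ell)$ for the eigenvalue $q$ is a character of order $\ell$ of $\overline\Pi$ with $r$ conjugates. Extending it to $\pi_1(X\otimes\F_{q^r})$ and inducing gives an irreducible lift of $\rb$.

\section{Summary}

Let $\rb$ be a semisimple representation of $\pi_1(U)$ modulo an odd prime $\ell\nmid q$, satisfying (H).

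\medskip\noindent
1. The orders at $T=q^{-1}$ of the Rankin--Selberg $L$-functions of its constituents define a quiver, with a dimension vector given by the multiplicities (Sections 2.1 and 6.1).

\medskip\noindent
2. The semisimple $\ell$-adic lifts of $\rb$ are fixed points of a polynomial map on tuples of matrices (Proposition \ref{P:model}).

\medskip\noindent
3. Every isolated admissible fixed point of such a map is a limit of irreducible fixed points of nearby maps (Theorem \ref{T:alg}).

\medskip\noindent
4. A reducible $\rb$ comes from a cusp form unramified on $U$ exactly when its quiver is strongly connected, its multiplicities satisfy \eqref{E:C1}, and, in the isotropic case, their common value is a power of $\ell$ (Section 6).

\appendix
\section{A polynomial model for Frobenius}

We prove Proposition \ref{P:model}. In this appendix $A$ is a free algebra over $\cO$.

\para{A.1} Let $\Lambda_0$ be the image of $\kk[\Pi_\infty]$ in $\End\rb$. It is a product of matrix algebras over $\kk$, and it is the quotient of $\Lambda$ by its radical $\mathfrak r$. By the finiteness of $H^1$ in Lemma \ref{L:coh}, the ring $\Lambda/(\overline{\mathfrak r^2}+\varpi\Lambda)$ is finite. Lifts $\lambda_1,\dots,\lambda_m$ of a set of its generators generate $\Lambda$ topologically. Let $\fn$ be the kernel of the map $A\to\Lambda_0$ which sends $x_i$ to $\lambda_i$. The rings $A/\fn^j$ are finite. Put $\widehat A=\varprojlim A/\fn^j$. We have a continuous surjection $p:\widehat A\to\Lambda$.

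\begin{lem}\label{L:section}
The map $p$ has a continuous $\cO$-algebra section $\iota$.
\end{lem}

\begin{proof}
Put $K_j=\ker p\cap\overline{\fn^j}$. Each $K_j/K_{j+1}$ is a finite $\Lambda_0$-bimodule. Under conjugation by $\Pi_\infty$ it is therefore a sum of direct summands of $\End\rb$, and its $H^2$ vanishes by Lemma \ref{L:coh}. So the homomorphism $\Pi_\infty\to\Lambda^\times$ lifts successively to the groups $(\widehat A/K_j)^\times$, and in the limit to $\widehat A^\times$. The resulting map $\cO[[\Pi_\infty]]\to\widehat A$ factors through $\Lambda$, by the definition of $\Lambda$.
\end{proof}

Let $\phi$ be the automorphism of $\Lambda$ given by conjugation by $\gamma$, and put $\hat g=\iota\circ\phi\circ p$. This is a continuous endomorphism of $\widehat A$. A continuous $\widehat A$-module on which $zbz^{-1}=\hat g(b)$ for all $b$ is killed by $\ker p$. It is thus the same thing as a $\Lambda$-module on which $z$ implements $\phi$. It remains to replace $\hat g$ by a polynomial map.

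\para{A.2} Let $V'$ be a non-zero direct summand of $\rb$, of rank $r$. Let $\cP$ be the completion of $C=\cO[M_r^m]^{GL_r}$ at the point defined by the $A$-module $V'$. Let $\cT$ be the $\cP$-algebra generated by the generic matrices in $M_r(\cP\otimes_C\cO[M_r^m])$. It is finite over $\cP$, by the finiteness of covariants. Each $f\in C$ defines a polynomial map $\cT^m\to\cP$. For any ideal $\mathfrak b\subset\cP$, this map sends tuples congruent modulo $\mathfrak b\cT$ to elements congruent modulo $\mathfrak b$.

For an ideal $I\subset A$, let $\fa(I)\subset\cP$ be generated by the non-leading coefficients of the characteristic polynomials of the elements of $I$. Its zero locus consists of the semisimple modules killed by $I$. So the non-leading coefficients for any element of $I\cT$ lie in the radical of $\fa(I)$. By the Cayley--Hamilton theorem, $I\cT$ is a nil ideal modulo $\fa(I)\cT$, hence a nilpotent one, as $\cT$ is noetherian. Thus, for every $s$,
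\begin{equation}\label{E:nil}
I^j\cT\subset\fa(I)^s\cT\qquad\text{for }j\gg0 .
\end{equation}
Taking $I=\fn$, we see that $A\to\cT$ extends continuously to $\widehat A$. So for $h\in\widehat A^m$ we may define the ideal
$$J_h=\bigl(f(h(x))-f(x):f\in C\bigr)\subset\cP .$$

\begin{lem}\label{L:finite}
The ring $\cP/J_{\hat g}$ is finite over $\cO$.
\end{lem}

\begin{proof}
Otherwise there is a local homomorphism $\cP/J_{\hat g}\to\kk'[[t]]$, with $\kk'$ finite, whose image is not contained in $\kk'$. It defines a continuous semisimple $\widehat A$-module $V$ over a finite extension $K$ of $\kk'((t))$. We enlarge $K$ when needed. The module $V$ is isomorphic to the semisimplification of $V\circ\hat g$, so it is a $\Lambda$-module. Then $V\circ\hat g=V\circ\phi$ is semisimple, and $V\circ\phi\simeq V$.

Let $S$ be an absolutely simple summand of $V$. Some power $\phi^f$ is implemented on $S$ by a matrix $z$, which we may take of determinant $1$. This matrix normalizes the order generated by $S(\Pi_\infty)$, so it lies in a compact group. Since $\gamma$ generates a pro-$\ell$ group, we may replace $z$ by its pro-$\ell$ part. Then $S$ extends to the open subgroup of $\Pi$ topologically generated by $\Pi_\infty$ and $\gamma^f$, which is the fundamental group of a constant field extension of $U$. By Theorem \ref{T:dJ}, the group $S(\overline\Pi)$ is finite.

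The group $S(\Pi_\infty)/S(\overline\Pi)$ is virtually pro-$\ell$ and has order prime to $\ell$, so $S(\Pi_\infty)$ is finite too. Hence $S$ is defined over a finite field, and so is $V$. Then $C$ maps into $\kk'$. As $C$ is dense in $\cP$, this is a contradiction.
\end{proof}

\para{A.3} As $V'$ runs through the summands of $\rb$, the points of the schemes $\Spec\cP/J_{\hat g}$ give finitely many semisimple $A$-modules. Let $I\subset\fn$ be the intersection of their annihilators. By Lemma \ref{L:finite}, $A/I$ is finite over $\cO$. Since $A$ is finitely generated, $I$ is then finitely generated as a left ideal, and each $A/I^j$ is finite over $\cO$. So the map $A/I^j\to\widehat A/\overline{I^j}$ has compact and dense image, and is onto.

Write $\fa=\fa(I)$. Choose $s\ge1$ such that $\fa^s\subset J_{\hat g}$ for every $V'$. By \eqref{E:nil}, choose $j\ge2$ such that $I^j\cT\subset\fa^{s+1}\cT$ for every $V'$. Finally, choose $g\in A^m$ with
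$$g_i-\hat g(x_i)\in\overline{I^j}\qquad(1\le i\le m).$$
Then $\fa^s\subset J_{\hat g}\subset J_g+\fa^{s+1}$, and Nakayama's lemma gives
\begin{equation}\label{E:det}
\fa^s\subset J_g .
\end{equation}

We can now check the proposition. Consider $\rb$, or a semisimple lift of one of its summands. Its restriction to $\Pi_\infty$ is semisimple and defines a point of some $\Spec\cP/J_{\hat g}$. So it is killed by $I$, the maps $g$ and $\hat g$ agree on it, and it is a $g$-module. It has the same submodules in both senses, since the $\lambda_i$ generate $\Lambda$ topologically.

Conversely, take a family of $g$-modules over $\cO$ or over $\Fl[[t]]$, with special fibre $V'$. Its generic fibre is semisimple over $A$ by Lemma \ref{L:cliff}, and it defines a point of $\Spec\cP/J_g$. By \eqref{E:det} it is killed by $I$.

Over $\Fl[[t]]$, the generic fibre is therefore a module over the finite-dimensional algebra $A/I\otimes\Fl$. So, as an $A$-module, it is obtained from $V'$ by extension of scalars. If it is irreducible, Lemma \ref{L:cliff} ii) shows that it is a twist of a constituent of $V'$. By Lemma \ref{L:isol}, $\rb$ is isolated. This proves i).

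Over $\cO$, the generic fibre has a stable lattice and is a continuous $\widehat A$-module on which $zbz^{-1}=\hat g(b)$. By A.1 it is a representation of $\Pi_\infty$ on which $z$ implements conjugation by $\gamma$. The operator $z$ is residually unipotent, like $\rb(\gamma)$, so $\gamma\mapsto z$ extends continuously to $\Z_\ell$. This gives a representation of $\Pi$, and proves ii).

For iii), put $H=\Hom(V_1,V_2)$. The assertion for $\Hom_A$ is clear. Every derivation $A\to H$ extends continuously to $\widehat A$ and vanishes on $\overline{I^2}$. So we may compute $\Phi$ with $\hat g$ in place of $g$, and we find
$$\Phi=p^*\circ\Phi_\Lambda\circ\iota^*,\qquad(\Phi_\Lambda\xi)(b)=z^{-1}\xi(\phi(b))z .$$
Here $\Phi_\Lambda$ acts on the continuous derivations $\Lambda\to H$. These are identified with the continuous $1$-cocycles of $\Pi_\infty$, and $\Phi_\Lambda$ is the action of $\gamma^{-1}$. Both $p^*$ and $\iota^*$ preserve inner derivations, and $\iota^*p^*=1$. Hence $\Phi$ on $\Ext^1_A(V_1,V_2)$ is the direct sum of $\gamma^{-1}$ on $H^1(\Pi_\infty,H)$ and of a zero operator. \qed

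\begin{thebibliography}{FKP}
\small
\bibitem[Be]{Be} J.~Bella\"\i che, \emph{\`A propos d'un lemme de Ribet}, Rend. Sem. Mat. Univ. Padova 109 (2003).
\bibitem[BC]{BC} J.~Bella\"\i che, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BD]{BD} J.~Bergstr\"om, N.~Dummigan, \emph{Eisenstein congruences for split reductive groups}, Selecta Math. 22 (2016).
\bibitem[BM]{BM} N.~Billerey, R.~Menares, \emph{Strong modularity of reducible Galois representations}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem[BK]{BK} G.~B\"ockle, C.~Khare, \emph{Mod $\ell$ representations of arithmetic fundamental groups, I}, Duke Math. J. 129 (2005).
\bibitem[BoS]{BoS} A.~Borisov, M.~Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. 160 (2005).
\bibitem[BS]{BS} I.~Burban, O.~Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).
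\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{A conjecture on arithmetic fundamental groups}, Israel J. Math. 121 (2001).
\bibitem[D1]{D1} P.~Deligne, \emph{Fonctions $L$ mod $\ell^n$ et modulo $p$}, in SGA $4\frac12$, Lecture Notes in Math. 569 (1977).
\bibitem[D2]{D2} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On a conjecture of Kashiwara}, Math. Res. Lett. 8 (2001).
\bibitem[EGA]{EGA} A.~Grothendieck, J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).
\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare, S.~Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022).
\bibitem[Fr]{Fr} D.~Fratila, \emph{Cusp eigenforms and the Hall algebra of an elliptic curve}, Compos. Math. 149 (2013).
\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{On de Jong's conjecture}, Israel J. Math. 157 (2007).
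\bibitem[Ha]{Ha} G.~Harder, \emph{A congruence between a Siegel and an elliptic modular form}, in The 1-2-3 of modular forms, Springer (2008).
\bibitem[Ka]{Ka} M.~Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).
\bibitem[La]{La} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LW]{LW} J.~Lang, P.~Wake, \emph{A modular construction of unramified $p$-extensions of $\mathbb Q(N^{1/p})$}, Proc. Amer. Math. Soc. Ser. B 9 (2022).
\bibitem[LP]{LP} L.~Le Bruyn, C.~Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. 317 (1990).
\bibitem[Li]{Li} D.~Litt, \emph{Arithmetic representations of fundamental groups, II: finiteness}, Duke Math. J. 170 (2021).
\bibitem[Lu]{Lu} Y.~Luo, \emph{Lifting mod $p$ Galois representations over global fields with prescribed ramification}, arXiv:2612.37126.
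\bibitem[Ma]{Ma} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem[NSS]{NSS} A.~Negu\c t, F.~Sala, O.~Schiffmann, \emph{Shuffle algebras for quivers as quantum groups}, arXiv:2111.00249.
\bibitem[Pa]{Pa} A.~P\'al, \emph{On the Eisenstein ideal of Drinfeld modular curves}, arXiv:0710.3569.
\bibitem[PW]{PW} M.~Papikian, F.-T.~Wei, \emph{On the Eisenstein ideal over function fields}, arXiv:1410.8277.
\bibitem[Re]{Re} M.~Reineke, \emph{Localization in quiver moduli}, J. Reine Angew. Math. 631 (2009).
\bibitem[Ri]{Ri} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem[Se]{Se} C.~S.~Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).
\bibitem[Vi]{Vi} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Progress in Math. 137 (1996).
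\bibitem[WE]{WE} C.~Wang-Erickson, \emph{Presentations of non-commutative deformation rings via $A_\infty$-algebras and applications to deformations of Galois representations and pseudorepresentations}, preprint.
\bibitem[Yo]{Yo} H.~Yoo, \emph{Non-optimal levels of a reducible mod $\ell$ modular representation}, Trans. Amer. Math. Soc. 371 (2019).
\end{thebibliography}

\end{document}
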